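\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\def\cH{\mathcal H}
\def\fA{\mathfrak A}
\def\fB{\mathfrak B}
\def\fC{\mathfrak C}
\def\fD{\mathfrak D}
\def\fE{\mathfrak E}
\def\ox{\otimes}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\rt{\mathrm{root}}
\DeclareMathOperator{\rk}{rk}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{para}[proposition]{}
\numberwithin{equation}{section}

\begin{document}

\title[Ground states of commuting Hamiltonians]
{On the preparation of ground states of two dimensional commuting Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every
Hamiltonian with commuting plaquette terms on an $n\times n$ square lattice has
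a ground state which is prepared exactly by a quantum circuit of $O(n^2)$ gates
and depth $O(\log n)$. Each gate acts on a bounded number of qudits. Nothing is
assumed about the local dimension, the ranks of the terms, translation
invariance or topological order. States of this kind span every joint
eigenspace of the terms. Both bounds are optimal, and so is the depth $O(n)$
that we obtain with geometrically local gates. Even a polynomial bound on the
number of gates was an open problem, already for qutrits. The proof cuts the
lattice along curves whose shapes are chosen during a balanced iteration, in
which algebras are merged together with idempotents of bounded rank. The energy
of our circuits can be evaluated classically, so that they can be found, to any
precision, in polynomial time with an $\mathsf{NP}$ oracle. This answers a
question of Irani and Jiang, and the two dimensional case of a question of
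Bostanci and Hwang.
\end{abstract}
\maketitle

\section*{Introduction}

The study of the complexity of commuting Hamiltonians begins with the work
\cite{BV} of Sergey Bravyi and Mikhail Vyalyi. They showed that commuting
two-body terms can be decoupled by decomposing the Hilbert space of each site.
On a lattice, this yields a ground state prepared by a circuit of constant
depth. For terms acting on the plaquettes of an $n\times n$ square lattice the
conclusion is false, as Kitaev's toric code \cite{Kit} shows. One can still
regard each row as a single site and apply \cite{BV}, but the number of gates
obtained in this way is exponential in $n$.

Our purpose is to determine how hard these ground states really are to prepare.
We show that $O(n^2)$ gates in depth $O(\log n)$ always suffice, without any
error (Theorem \ref{thm:main}).

Polynomial size circuits were known in special cases. For qubits they were
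found by Aharonov, Kenneth and Vigdorovich \cite{AKV}, and for terms which are
tensor products of single site operators by Irani and Jiang \cite{IJ}. For
quantum double and string-net models there are circuits of logarithmic depth
\cite{AV}, \cite{KRV}. Kim, Kitaev and Ranard \cite{KKR} obtain sequential
circuits under additional local hypotheses related to topological order. Other
works certify the existence of a ground state without preparing one. This is
done by Schuch \cite{Sch} for qubits, by Hastings \cite{Has} under assumptions
on certain central elements, by Irani and Jiang \cite{IJ} for qutrits, and by
Bostanci and Hwang \cite{BH} for terms of rank one; see \cite{SZ} for a recent
account. It is asked in \cite{IJ} whether polynomial size circuits exist for
qutrits. In \cite{BH} the possibility is raised that ground states in two or
three dimensions cannot be prepared in quantum polynomial time even with an
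$\mathsf{NP}$ oracle.

Our proof loosely resembles a construction in Gabriella B\"ohm's paper \cite{Bohm}. There a
chain of algebras, such as the local observables of a weak Hopf spin chain, is
multiplied together by merging neighbours. Each partial product is kept as a
pair consisting of a tensor product and an idempotent on it, and then the
merging can follow any bracketing. A row of plaquette terms also gives a chain
of algebras. They need not be related by weak distributive laws, which
the theorems of \cite{Bohm} require.

In Section \ref{sec:mask} we merge such pairs along a balanced bracketing. The
main difficulty is to keep the ranks of the idempotents bounded. We achieve this
by deciding the shape of the cut during the iteration. At each step, either the
idempotent can be refined to one of small rank, or the cut can be moved over
two plaquettes, and then the algebra can be replaced by a much smaller one. The
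outcome is a projection which decouples the two sides of the cut. Matrix
product projections with a similar role, on straight cuts, were proposed in
\cite{Has} under the name of masks, and we keep this name.

In Section \ref{sec:tree} we turn nested algebras of bounded rank into exact
circuits. Section \ref{sec:main} combines the two constructions to prove the
main theorem. In Section \ref{sec:ex} we treat other lattices and check that
the bounds are optimal. The final Section \ref{sec:search} deals with the
problem of finding the circuits.

We make no attempt to optimize constants. Whether polynomial size circuits
exist in three dimensions is not settled here.

\section{Preliminaries on commuting Hamiltonians}\label{sec:prelim}

This section fixes the setting and collects some elementary facts. Hilbert
spaces are finite dimensional. By an {\em algebra} we mean a $*$-algebra of
operators containing the identity, and projections are orthogonal.

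\begin{para}{\bf Commuting Hamiltonians.}\label{par:ham}
Fix integers $n,d\geq 2$. A {\em site} is a point $(x,y)\in\ZZ^2$, lying in
column $x$ and row $y$. Each site of the square $\{0,\dots,n-1\}^2$ carries a
Hilbert space of dimension at most $d$, and every other site carries $\CC$.
These spaces have fixed orthonormal bases, each with a distinguished member
$|0\rangle$. For a set $S$ of sites, $\cH_S$ is the tensor product of their
spaces and $L(S)$ is the algebra of all operators on $\cH_S$. We regard $L(S)$
as a subalgebra of $L(\ZZ^2)$ and say that its elements {\em act on} $S$.

The {\em plaquette} at $(x,y)$ is $\{x,x+1\}\times\{y,y+1\}$. A {\em commuting
Hamiltonian} is a sum $h=\sum h_{x,y}$ of pairwise commuting self-adjoint
operators, one acting on each plaquette contained in the square. A joint
eigenspace of the $h_{x,y}$ is the range of a product
$$
\Pi=\prod P_{x,y},
$$
where $P_{x,y}$ is a spectral projection of $h_{x,y}$. The ground space of $h$
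is a sum of joint eigenspaces. For plaquettes not contained in the square we
put $P_{x,y}=1$.

In Sections \ref{sec:mask} and \ref{sec:main} we fix such a commuting family
$\{P_{x,y}\}$ and call its members the {\em terms}. A term {\em meets} a set of
sites if its plaquette does.
\end{para}

\begin{para}{\bf Circuits.}
A circuit may use ancillas of dimension $d$. Sites and ancillas are both called
{\em qudits}. A {\em gate} is a unitary on at most $400$ qudits, not
necessarily close to each other. The {\em depth} is the number of layers, each
consisting of gates on disjoint sets of qudits. A circuit {\em prepares} a unit
vector $\Psi$ if it takes $|0\cdots0\rangle$ to $\Psi\ox|0\cdots0\rangle$, so
that the ancillas are restored.

If each qudit is encoded in $\lceil\log_2d\rceil$ qubits, then every gate is
exactly a product of $d^{O(1)}$ two-qubit unitaries \cite{Bar}. Thus passing to
two-qubit gates multiplies size and depth by a polynomial in $d$. All constants
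implied by $O(\cdot)$ are absolute unless stated otherwise.
\end{para}

\begin{para}{\bf Slices.}
An {\em $S$-slice} of an operator $X$ is a partial matrix element
$\langle\xi|X|\eta\rangle\in L(S)$, with $\xi,\eta\in\cH_{S^c}$. Algebras
generated by slices are the basic tool of \cite{BV} and \cite{Has}. Expanding
$X$ in matrix units, one obtains the following.
\begin{itemize}
\item[(S1)] Let $S_1,\dots,S_m$ be disjoint and let $\fA_i\subseteq L(S_i)$ be
algebras. Then $X$ lies in $\fA_1\ox\dots\ox\fA_m\ox L((\bigcup S_i)^c)$ if and
only if its $S_i$-slices lie in $\fA_i$ for all $i$.
\item[(S2)] Let $X$ and $X'$ commute, and let them act on sets whose
intersection is contained in $S$. Then $X'$ commutes with the $S$-slices of
$X$. This applies in particular when $X'$ acts on $S$.
\item[(S3)] The dimension of the span of the $S$-slices of $X$, called its
{\em Schmidt rank} at $S$, is submultiplicative in $X$.
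\end{itemize}
\end{para}

\begin{para}{\bf The rank of an idempotent.}
For a projection $e$ in an algebra $\fA$, let $\rk_\fA(e)$ be the number of
summands in a decomposition of $e$ into minimal projections of $\fA$.
Equivalently, it is the ordinary rank of $e$ in the direct sum of the
irreducible representations of $\fA$, each taken once. We use these properties.
\begin{itemize}
\item[(R1)] Rank is additive on orthogonal sums and subadditive on joins.
Projections which are equivalent in $\fA$ have equal ranks. For $X\in\fA$, the
range projection of $Xe$ has rank at most $\rk_\fA(e)$. Moreover,
$\dim e\fA e\leq\rk_\fA(e)^2$.
\item[(R2)] If $e\in\fB\subseteq\fA$, then $\rk_\fB(e)\leq\rk_\fA(e)$.
\item[(R3)] $\rk_{\fA\ox\fB}(e\ox e')=\rk_\fA(e)\rk_\fB(e')$.
\item[(R4)] Let $f$ be a projection commuting with $\fA$, and put
$\fA[f]:=\fA f+\fA(1-f)$. Then $\rk_{\fA[f]}(ef)\leq\rk_\fA(e)$.
\end{itemize}
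For the last one, note that if $b$ is minimal in $\fA$ then
$bf\,\fA[f]\,bf=\CC bf$.
\end{para}

\begin{para}{\bf Weak wreath products.}
For commuting algebras $\fA$ and $\fB$, the multiplication
$\fA\ox\fB\to\fA\fB$ is a surjective homomorphism of semisimple algebras, so it
has a bimodule section. By \cite[Paragraph 1.6]{Bohm}, this makes $\fA\fB$ a
weak wreath product; $\fA[f]$ is the simplest example. In
\cite[Section 2]{Bohm}, longer products are formed two factors at a time, in
any bracketing, for algebras related by weak distributive laws obeying the
Yang-Baxter equation.

The slices of consecutive terms along a row generate a chain of algebras in
which only neighbours may fail to commute, as in the spin chains of
\cite[Section 3]{Bohm}. No distributive law is available here to supply the
idempotents, and we shall have to choose them. The pair assigned to a bracket
$I$ will be $(\fE_I,a_If_I)$ in Lemma \ref{lem:iterate}.
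\end{para}

\section{Cuts and the iterated construction of masks}\label{sec:mask}

In this section we cut the lattice near row $0$. The cut is built along a tree
of intervals, together with a projection that decouples its two sides and has
small rank on every interval of the tree.

\begin{para}{\bf The bracketing.}\label{par:tree}
We use a rooted tree whose {\em nodes} are intervals $I=[u,v]$ of integers. The
children of $I$ partition $[u+1,v-1]$. A node of level $0$ consists of two
integers and has no children. A node of odd level has two children and a node
of positive even level has one, always of the preceding level. Thus a node of
level $2k$ has $6\cdot2^k-4$ elements.

The {\em columns of} $I$ are $3u,\dots,3v+1$, and its {\em end columns} are
$3u$ and $3v+1$. The {\em own columns} of $I$ are those which are not columns
of a child. If $I$ has $c$ children, they are $3u,3u+1,3v,3v+1$ and $c+1$
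further columns, which are congruent to $2$ modulo $3$. So there are at most
seven of them. Disjoint nodes have disjoint sets of columns.

For the root we take the interval starting at $0$, of the least even level
whose columns include $0,\dots,n-1$. The tree has $O(n)$ nodes and $O(\log n)$
levels. Each integer in the root is an endpoint of exactly one node.

Define numbers $R_I$ and $\rho_I$ recursively by
\begin{equation}\label{eq:rho}
R_I:=d^{\,c+3}\prod_{K\text{ child of }I}\rho_K,\qquad
\rho_I:=d^4\sqrt{R_I}\,.
\end{equation}
At level $0$ we have $\rho_I=d^{11/2}$. Since $4+(5+2\cdot19)/2\leq26$ and
$4+(4+26)/2=19$, induction gives $\rho_I\leq d^{19}$ at even levels and
$\rho_I\leq d^{26}$ at odd levels.
\end{para}

\begin{para}{\bf Cuts.}
A {\em cut} is a subset $J$ of the root interval. It determines the region
$$
D:=\{(x,y)\mid y\leq0\}\cup\{(3j,1),(3j+1,1)\mid j\in J\}.
$$
A term is {\em inner} if its plaquette is contained in $D$, and {\em outer}
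otherwise. Put $Q_j:=P_{3j,0}$. The inner terms are the $P_{x,y}$ with $y<0$
and the $Q_j$ with $j\in J$.

For a node $I=[u,v]$, let $Y_I$ consist of the sites of $D$ in rows $0$ and $1$
and in the columns of $I$. We split it into
$$
Y_I^\circ:=\{(x,0)\mid 3u+1\leq x\leq3v\}\cup\bigcup_{K\text{ child of }I}Y_K
\qquad\text{and}\qquad Z_I:=Y_I\setminus Y_I^\circ .
$$
Exactly $c+3$ sites of $Y_I^\circ$ lie in own columns of $I$, and $Z_I$
contains all sites of $Y_I$ in the end columns. We call $I$ {\em flat} if
$u,v\notin J$ and {\em raised} if $u,v\in J$. Then $Z_I$ has two or six sites,
respectively. For a node of level $0$ the pictures are as follows, with
$\bullet$ marking $Y_I^\circ$ and $\circ$ marking $Z_I$.
$$
\text{flat: }
\begin{array}{ccccc}
\cdot&\cdot&\cdot&\cdot&\cdot\\
\circ&\bullet&\bullet&\bullet&\circ
\end{array}
\qquad\qquad\text{raised: }
\begin{array}{ccccc}
\circ&\circ&\cdot&\circ&\circ\\
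\circ&\bullet&\bullet&\bullet&\circ
\end{array}
$$
Put $Y:=Y_\rt$. We consider three kinds of algebras:
\begin{itemize}
\item $\fA$ is generated by the $Y$-slices of all outer terms;
\item $\fA_I$ is generated by the $Y_I$-slices of the outer terms other than
$P_{3u-1,0}$ and $P_{3v+1,0}$;
\item $\fA_I^\circ$ is generated by the $Y_I^\circ$-slices of the outer terms
other than $Q_u$ and $Q_v$.
\end{itemize}
A term which does not meet a set has only scalar slices on it. Hence $Y_I$ and
$\fA_I$ depend only on $J\cap[u,v]$, while $Y_I^\circ$ and $\fA_I^\circ$ depend
only on $J\cap[u+1,v-1]$.
\end{para}

\begin{lemma}\label{lem:geom}
For any cut and any node $I$, the following hold.
\begin{itemize}
\item[(1)] $\fA_K\subseteq\fA_I$ for all nodes $K\subseteq I$, and
$\fA_\rt=\fA$.
\item[(2)] $\fA_I^\circ$ is generated by the algebras $\fA_K$ of the children
$K$ of $I$, together with some operators acting on
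$Y_I^\circ\setminus\bigcup_KY_K^\circ$.
\item[(3)] If $I$ is flat, then $\fA_I$ is generated by $\fA_I^\circ$ together
with some operators acting on own columns of $I$.
\item[(4)] If $I$ is raised, then every outer term lies in
$\fA_I^\circ\ox L((Y_I^\circ)^c)$. In particular,
$\fA_I\subseteq\fA_I^\circ\ox L(Z_I)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Take a term occurring in the definition of $\fA_I$ which meets $Y_I$. It is
either some $P_{x,0}$ with $3u\leq x\leq3v$, or some $P_{x,1}$ with
$3u-1\leq x\leq3v+1$. The sites $(3u-1,1)$ and $(3v+2,1)$ are never in $D$. So
in both cases the plaquette meets $D$ only inside $Y_I$, and the slices span
the same space on $Y_I$ as on any larger subset of $D$. This gives the
inclusions. For the root, the two omitted terms are equal to $1$.

(2) Take a term occurring in the definition of $\fA_I^\circ$ which meets
$Y_I^\circ$. Either it is one of the terms just considered, for some child $K$,
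or it is some $P_{x,0}$ meeting an own column congruent to $2$ modulo $3$.
Those of the first kind generate the algebras $\fA_K$. Those of the second kind
meet a child at most in an end column, so they meet no $Y_K^\circ$.

(3) The terms which meet $Y_I^\circ$ and contribute to $\fA_I^\circ$ do not
meet $Z_I=\{(3u,0),(3v+1,0)\}$. The only further terms contributing to $\fA_I$
are $Q_u$ and $Q_v$, which act on own columns.

(4) Now $Q_u$ and $Q_v$ are inner, so no outer term is omitted in the
definition of $\fA_I^\circ$. Apply (S1).
\end{proof}

\begin{lemma}\label{lem:iterate}
Let $\psi$ be any non-zero vector. There is a cut for which every node is flat
or raised, together with projections $a_I\in\fA_I$, algebras
$\fE_I\subseteq L(Y_I)$ and, for the raised nodes, central projections $z_I$ of
$\fA_I^\circ$, such that the following hold.
\begin{itemize}
\item[(a)] $a_I\leq a_K$ for all nodes $K\subseteq I$.
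\item[(b)] The product $f_I$ of the $z_K$ over the raised nodes $K\subseteq I$
is a projection. It acts on $Y_I^\circ$ and commutes with $\fA_I$.
\item[(c)] $\fE_I$ contains $\fA_I$, $f_I$ and $L(Z_I)$. For $K\subsetneq I$,
both $\fE_I$ and $\fA_I^\circ$ are contained in
$\fE_K\ox L(Y_I\setminus Y_K)$.
\item[(d)] $\rk_{\fE_I}(a_If_I)\leq\rho_I$.
\item[(e)] The vector $a_\rt\psi$ is non-zero, and it is fixed by every $z_I$.
\end{itemize}
\end{lemma}

\begin{proof}
We treat the nodes one at a time, each after its children. When $I=[u,v]$ is
treated, we decide whether $u$ and $v$ belong to $J$. By (a), the projections
$a_K$ constructed so far commute. We maintain the condition that the vector
$\varphi$, obtained by applying all of them to $\psi$, is non-zero.

At the turn of $I$, the set $Y_I^\circ$ and the algebra $\fA_I^\circ$ are
already determined. With $K$ running over the children of $I$, put
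$$
a^\circ:=\prod_Ka_K,\qquad f^\circ:=\prod_Kf_K,\qquad
\fE^\circ:=\bigotimes_K\fE_K\ox L\Big(Y_I^\circ\setminus\bigcup_KY_K\Big).
$$
By Lemma \ref{lem:geom}(2), and by (b) and (c) for the children, we have
$a^\circ\in\fA_I^\circ\subseteq\fE^\circ$, and the projection
$f^\circ\in\fE^\circ$ commutes with $\fA_I^\circ$. Also
$a^\circ\varphi=\varphi$. By (R3) and (d),
\begin{equation}\label{eq:before}
\rk_{\fE^\circ}(a^\circ f^\circ)\leq R_I .
\end{equation}

Call a minimal projection $b$ of $\fA_I^\circ$ {\em heavy} if
$\rk_{\fE^\circ}(bf^\circ)>d^2\sqrt{R_I}$, and {\em light} otherwise. If
$w\in\fA_I^\circ$ implements an equivalence of $b$ and $b'$, then
$wf^\circ\in\fE^\circ$ implements an equivalence of $bf^\circ$ and
$b'f^\circ$. So heaviness depends only on the simple summand of $\fA_I^\circ$
containing $b$. Let $z$ be the central projection of $\fA_I^\circ$ onto the sum
of the heavy summands.

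Write $a^\circ=\sum_\nu b_\nu$ as an orthogonal sum of minimal projections of
$\fA_I^\circ$. Then $a^\circ z$ is the sum of the heavy $b_\nu$. The ranks of
the $b_\nu f^\circ$ in $\fE^\circ$ add up to the left hand side of
\eqref{eq:before}. Hence
\begin{equation}\label{eq:heavy}
\rk_{\fA_I^\circ}(a^\circ z)\leq d^{-2}\sqrt{R_I}\,.
\end{equation}

{\em Case 1: some light $b_\nu$ satisfies $b_\nu\varphi\neq0$.} Make $I$ flat
and put
$$
a_I:=b_\nu,\qquad\fE_I:=\fE^\circ\ox L(Z_I).
$$
Then $f_I=f^\circ$. This projection acts trivially on the own columns of $I$,
and $\fE_I$ contains all operators on the sites of $Y_I$ in those columns. So
Lemma \ref{lem:geom}(3) shows that $a_I\in\fA_I\subseteq\fE_I$ and that $f_I$
commutes with $\fA_I$. As $Z_I$ has two sites, (R3) gives
$$
\rk_{\fE_I}(a_If_I)\leq d^2\cdot d^2\sqrt{R_I}=\rho_I .
$$
The vector $\varphi$ is replaced by $b_\nu\varphi\neq0$.

{\em Case 2: every light $b_\nu$ annihilates $\varphi$.} Then
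$z\varphi=\varphi$. Make $I$ raised and put
$$
a_I:=a^\circ,\qquad z_I:=z,\qquad\fE_I:=\fA_I^\circ[f^\circ]\ox L(Z_I).
$$
Then $f_I=f^\circ z$, and $a_I\in\fA_I$ by Lemma \ref{lem:geom}(1). Lemma
\ref{lem:geom}(4) shows that $\fA_I\subseteq\fE_I$ and that $f_I$ commutes with
$\fA_I$. As $Z_I$ has six sites, (R3), (R4) and \eqref{eq:heavy} give
$$
\rk_{\fE_I}(a_If_I)\leq d^6\cdot d^{-2}\sqrt{R_I}=\rho_I .
$$
The vector $\varphi$ does not change.

In both cases $a_I\leq a^\circ$ and $\fE_I\subseteq\fE^\circ\ox L(Z_I)$. This
completes the verification of (a)--(d).

At the end of the process $\varphi=a_\rt\psi$, so this vector is non-zero. Let
$I$ be raised, and let $\varphi_I$ be the value of $\varphi$ at its turn. Then
$z_I\varphi_I=\varphi_I$, and $a_\rt\varphi_I=a_\rt\psi$ by (a). By Lemma
\ref{lem:geom}(4), $z_I$ commutes with all outer terms, hence with $\fA$ by
(S2). Therefore it fixes $a_\rt\psi$.
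\end{proof}

The projection $z_I$ need not commute with the two inner terms $Q_u$ and $Q_v$.
To correct this, for each raised node $I=[u,v]$ we put
$$
g_I:=z_I\wedge Q_uQ_v\in L(Y_I),
$$
the projection onto the intersection of the two ranges. It belongs to the
algebra generated by $z_I$ and $Q_uQ_v$.

\begin{lemma}\label{lem:commute}
The inner terms commute with $\fA$. The projections $g_I$ commute with all
terms, with $\fA$, and with each other.
\end{lemma}

\begin{proof}
The non-trivial sites shared by an inner and an outer term lie in $Y$. So the
first claim follows from (S2).

Let $I=[u,v]$ be raised. As $g_I\leq Q_uQ_v$, it commutes with $Q_u$ and $Q_v$.
Any other term $T$ commutes with $Q_uQ_v$, so it is enough to show that $T$
commutes with $z_I$. For outer $T$ this follows from Lemma \ref{lem:geom}(4).
For inner $T$ there are three possibilities.
\begin{itemize}
\item If $T=Q_j$ with $j\notin I$, then $T$ does not meet $Y_I^\circ$.
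\item If $T=Q_j$ with $u<j<v$, then $T$ acts on $Y_I^\circ$. So it commutes
with $\fA_I^\circ$ by (S2).
\item If $T=P_{x,y}$ with $y<0$, then $T$ can meet an outer term only in row
$0$. An outer term which meets $Y_I^\circ$ has all of its sites of row $0$ in
$Y_I^\circ$. So again $T$ commutes with $\fA_I^\circ$ by (S2).
\end{itemize}
Thus $g_I$ commutes with all terms. Since it acts on $Y$, it commutes with
$\fA$ by (S2).

If $K$ and $I$ are disjoint, then $g_K$ and $g_I$ act on disjoint sets. If
$K\subsetneq I$, then $g_K$ acts on $Y_I^\circ$ and commutes with all terms.
Hence it commutes with $z_I\in\fA_I^\circ$ and with $Q_uQ_v$, and so with
$g_I$.
\end{proof}

\begin{theorem}\label{thm:mask}
Let $\psi$ be a non-zero vector fixed by all $Q_j$. Then there are a cut and a
projection $p\in L(Y)$, called a {\em mask}, with the following properties.
\begin{itemize}
\item[(i)] $p\psi\neq0$.
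\item[(ii)] $p$ commutes with all inner terms.
\item[(iii)] $p\fA p=\CC p$.
\item[(iv)] For every node $I$, the $Y_I$-slices of $p$ and of all outer terms
lie in an algebra $\fD_I\subseteq L(Y_I)$, which contains a projection $e_I$
such that $p\leq e_I$ and $\rk_{\fD_I}(e_I)\leq d^{26}$.
\end{itemize}
\end{theorem}

\begin{proof}
Take the data of Lemma \ref{lem:iterate}. By (e), there is a minimal projection
$a\leq a_\rt$ of $\fA$ such that $a\psi\neq0$. Put
$$
p:=a\prod_{K\text{ raised}}g_K .
$$
By Lemma \ref{lem:commute}, this is a projection obeying (ii). Property (iii)
holds since $p\leq a$ and $a\fA a=\CC a$. For a raised node $K=[u,v]$, the
operators $z_K$, $Q_u$ and $Q_v$ commute with $\fA$ and fix $a_\rt\psi$. So
they fix $a\psi$, and then so does $g_K$. Thus $p\psi=a\psi$, proving (i).

For (iv), write $p=Gp'$, where $G$ is the product of the $g_K$ with
$K\subseteq I$, and $p'$ is the product of the remaining factors. Then $G$ acts
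on $Y_I$, and it commutes with $p'$ and with all terms. Let $\fB$ be the
algebra of those elements of $\fE_I$ which commute with $G$, and put
$$
\fD_I:=\fB[G],\qquad e_I:=a_IG .
$$

Every factor of $p'$ lies in $\fE_I\ox L(Y\setminus Y_I)$. For $a\in\fE_\rt$
this follows from (c). For $g_K$ with $K$ disjoint from $I$ it is clear. For
$K=[u,v]\supsetneq I$, it holds for $z_K\in\fA_K^\circ$ by (c) and for $Q_uQ_v$
because these terms do not meet $Y_I$; hence it holds for $g_K$. So the
$Y_I$-slices of $p'$ lie in $\fE_I$. The same is true of the $Y_I$-slices of
any outer term, since they lie in $\fA_I$ or in $L(Z_I)$. By (S2), all these
slices commute with $G$, so they lie in $\fB$. Therefore $\fD_I$ contains the
required slices.

Clearly $p\leq e_I$. Since $G\leq g_K\leq z_K$ for all raised $K\subseteq I$,
we have $G\leq f_I$. As $a_I\in\fA$ commutes with $G$, it follows that
$a_If_I\in\fB$ and $e_I=(a_If_I)G$. Now (R4), (R2) and (d) give
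$$
\rk_{\fD_I}(e_I)\leq\rk_\fB(a_If_I)\leq\rk_{\fE_I}(a_If_I)\leq d^{26}.
\qedhere
$$
\end{proof}

\section{Tree circuits}\label{sec:tree}

In this section we show that a partial isometry has an exact circuit of
logarithmic depth whenever its slices generate small algebras. The construction
is modelled on the way the Schur transform is assembled from Clebsch-Gordan
transforms in \cite{BCH}.

\begin{para}{\bf Bands and tree circuits.}\label{par:circuit}
A {\em band} $T$ consists of the sites in four consecutive rows and in the
columns of the root. We write $T_I$ for its part in the columns of a node $I$,
and $T_I^{\mathrm{own}}$ for its part in the own columns of $I$.

Give each node $I$ a register $M_I$ of $121$ ancillas. A {\em tree circuit} on
$T$ has the form $U^*GU$. Here $G$ is a gate on $M_\rt$, and $U$ is a product
of gates $U_I$, one for each node, applied level by level starting from level
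$0$. The gate $U_I$ acts on $T_I^{\mathrm{own}}$, on $M_I$, and on the
registers of the children of $I$. These are at most $28+3\cdot121\leq400$
qudits. A tree circuit has $O(n)$ gates and ancillas, and depth $O(\log n)$.
\end{para}

\begin{definition}
For an operator $W\in L(T)$, let $\fC_I$ be the algebra generated by its
$T_I$-slices. The {\em width} of $W$ at the node $I$ is $\rk_{\fC_I}(1)$.
\end{definition}

\begin{lemma}\label{lem:width}
Let $X\in L(T)$ have Schmidt rank at most $\chi$ at $T_I$, and let $E\in L(T)$
be a projection. Suppose that the $T_I$-slices of $X$ and of $E$ lie in an
algebra $\fD\subseteq L(T_I)$, and that $E\leq e$ for some projection
$e\in\fD$. Then the width of $XE$ at $I$ is at most $(\chi+1)\rk_\fD(e)+1$.
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_\chi\in\fD$ span the slices of $X$. The slices of $E=eEe$ lie
in $e\fD e$, so those of $XE$ lie in $\sum_kX_ke\fD e$. Let $\bar e\in\fD$ be
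the join of $e$ and the range projections of the $X_ke$. By (R1), its rank is
at most $(\chi+1)\rk_\fD(e)$. The slices of $XE$ lie in the algebra
$\bar e\fD\bar e+\CC(1-\bar e)$, so the claim follows by (R2).
\end{proof}

\begin{theorem}\label{thm:tree}
Let $W\in L(T)$ be a partial isometry of width at most $d^{121}$ at every node.
Then there are a unitary $w\in L(T)$ with $wW^*W=W$, and a tree circuit which
takes $\xi\ox|0\cdots0\rangle$ to $w\xi\ox|0\cdots0\rangle$ for all
$\xi\in\cH_T$.
\end{theorem}

\begin{proof}
Let $K$ run over the children of $I$. A $T_K$-slice of a $T_I$-slice of $W$ is
a $T_K$-slice of $W$. Hence by (S1),
\begin{equation}\label{eq:nested}
\fC_I\subseteq\bigotimes_K\fC_K\ox L(T_I^{\mathrm{own}}).
\end{equation}
Let $\pi_I$ be the direct sum of the irreducible representations of $\fC_I$,
each taken once. Its dimension is the width at $I$, so we can realize it on a
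subspace $N_I$ of the register $M_I$.

By \eqref{eq:nested}, $\bigotimes_K\pi_K\ox\mathrm{id}$ restricts to a
representation $\sigma_I$ of $\fC_I$ on
$$
F_I:=\bigotimes_KN_K\ox\cH_{T_I^{\mathrm{own}}}.
$$
Every irreducible representation occurs in $\sigma_I$ at most $\dim F_I$ times.
So there is an isometry $s_I:F_I\to F_I\ox N_I$ such that
$$
s_I\,\sigma_I(X)=(1\ox\pi_I(X))\,s_I\qquad\text{for all }X\in\fC_I .
$$
Choose a gate $U_I$ which takes $\eta\ox|0\cdots0\rangle$ to $s_I\eta$ for all
$\eta\in F_I$.

Let $\hat s_I$ be the isometry on $\cH_{T_I}$ obtained by applying the gates of
all nodes contained in $I$, with their registers initially in
$|0\cdots0\rangle$. We claim that it leaves $M_I$ in the subspace $N_I$, and
that
\begin{equation}\label{eq:intertwine}
\hat s_IX=(1\ox\pi_I(X))\,\hat s_I\qquad\text{for all }X\in\fC_I .
\end{equation}
Assume this for the children. Then $\bigotimes_K\hat s_K\ox1$ intertwines each
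element of the right hand side of \eqref{eq:nested} with its image under
$\bigotimes_K\pi_K\ox\mathrm{id}$. In particular, it intertwines $X\in\fC_I$
with $\sigma_I(X)$. Composing with $s_I$ proves the claim for $I$.

The partial isometry $W$ lies in the finite dimensional algebra $\fC_\rt$. So
$1-W^*W$ and $1-WW^*$ are equivalent in it, and $W$ extends to a unitary
$w\in\fC_\rt$. Let $G$ be a gate on $M_\rt$ extending $\pi_\rt(w)$. By
\eqref{eq:intertwine},
$$
GU(\xi\ox|0\cdots0\rangle)=G\hat s_\rt\xi=\hat s_\rt w\xi
=U(w\xi\ox|0\cdots0\rangle).
$$
Applying $U^*$ finishes the proof.
\end{proof}

\section{The preparation of eigenstates}\label{sec:main}

We now place masks throughout the lattice. They bound thin islands, whose
states can be prepared independently. The terms between the islands are then
imposed all at once.

\begin{para}{\bf Two-round circuits.}
For $t\in\ZZ$, let $T^t$ be the band in rows $4t-2,\dots,4t+1$, and let
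$\tilde T^t$ be the band in rows $4t,\dots,4t+3$. A {\em two-round circuit}
consists of a tree circuit on each $T^t$, followed by a tree circuit on each
$\tilde T^t$. Every tree circuit has its own ancillas, and bands which miss the
square are omitted. The bands of one round are disjoint, so their circuits run
in parallel.
\end{para}

\begin{theorem}\label{thm:main}
For any commuting Hamiltonian on the $n\times n$ square, and any local
dimension $d$, every joint eigenspace of the summands is spanned by unit
vectors which are prepared exactly by two-round circuits. In particular, there
is a ground state which is prepared exactly by a circuit of depth $O(\log n)$,
with $O(n^2)$ gates and $O(n^2)$ ancillas.
\end{theorem}

\begin{proof}
Let $\Pi$ be as in Paragraph \ref{par:ham} and let $\psi$ be a non-zero vector
in its range. It suffices to prepare a vector in the range of $\Pi$ which is
not orthogonal to $\psi$.

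{\em Choice of the masks.} By translation and reflection, Theorem
\ref{thm:mask} applies to any row, with the outer side above or below it. For
each $t$ we use it twice. At row $4t$, with the outer side above, it gives a
mask $p_t^+$ on a set $Y_t^+$ in rows $4t$ and $4t+1$. At row $4t-1$, with the
outer side below, it gives a mask $p_t^-$ on a set $Y_t^-$ in rows $4t-2$ and
$4t-1$. For a pair of rows which misses the square, we take the empty cut and
the mask $1$.

We choose the other masks one after another, each for the vector obtained by
applying the earlier masks to $\psi$. This vector is non-zero by (i). It is
fixed by the relevant terms $Q_j$, because they act on the current pair of
rows, while the earlier masks act on other rows. At the end, we can pick a
product $s$ of basis vectors such that
$\langle s,\prod_tp_t^-p_t^+\psi\rangle\neq0$. Then
$$
\Phi:=\Pi\prod_tp_t^-p_t^+\,s
$$
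lies in the range of $\Pi$, and $\langle\Phi,\psi\rangle\neq0$. We shall
prepare $\Phi/\|\Phi\|$.

{\em Islands and seams.} Let $\Gamma_t$ be the product of the terms whose
plaquettes lie in the {\em island} $Y_t^-\cup Y_t^+\subseteq T^t$. These terms
are inner for both of its cuts. Every other term different from $1$ has its
plaquette in exactly one band $\tilde T^t$, and it is outer for the cuts of
$p_t^+$ and $p_{t+1}^-$. Let $\Sigma_t$ be the product of these terms in
$\tilde T^t$. Then $\Pi=\prod_t\Sigma_t\prod_t\Gamma_t$, so that
\begin{equation}\label{eq:Phi}
\Phi=\prod_t\Sigma_t\ \bigotimes_t\xi_t,\qquad\text{where}\quad
\xi_t:=\Gamma_tp_t^-p_t^+s_t\in\cH_{T^t}
\end{equation}
and $s_t$ is the part of $s$ on $T^t$. In particular, $\xi_t\neq0$.

A term which lies partly inside and partly outside the columns of a node $I$
meets them only in an end column. The two end columns contain eight sites of a
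band. Since the terms commute, it follows that $\Gamma_t$ and $\Sigma_t$ have
Schmidt rank at most $d^{16}$ at $T_I^t$ and at $\tilde T_I^t$, respectively.

{\em The first round.} By (iv) and (R1), a mask has Schmidt rank at most
$d^{52}$ at $T_I^t$. Write the partial isometry
$\|\xi_t\|^{-1}|\xi_t\rangle\langle0\cdots0|$ as $XE$. Here $E$ is the
projection onto $|0\cdots0\rangle$, and $X$ is
$\|\xi_t\|^{-1}\Gamma_tp_t^-p_t^+$ times a product of single site unitaries
taking $|0\cdots0\rangle$ to $s_t$. By (S3), Lemma \ref{lem:width} applies with
$\fD=L(T_I^t)$, with $e$ of rank one, and with $\chi=d^{16+52+52}$. The width
is thus at most $d^{120}+2\leq d^{121}$. By Theorem \ref{thm:tree}, the first
round can prepare
$$
\Xi:=\bigotimes_t\xi_t/\|\xi_t\| .
$$

{\em The second round.} Let $B_t:=\tilde T^t\setminus(Y_t^+\cup Y_{t+1}^-)$,
and let $r_t\in L(B_t)$ be the projection onto the part of $s$ on $B_t$. Put
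$$
E_t:=p_t^+\ox r_t\ox p_{t+1}^-\in L(\tilde T^t).
$$
By (ii), both masks of an island commute with $\Gamma_t$, so they fix $\xi_t$.
Moreover, $B_t$ meets no island. Hence $E_t\Xi=\Xi$ for all $t$.

Let $\fA_t^+$ and $\fA_{t+1}^-$ be the algebras $\fA$ of the two cuts in
$\tilde T^t$. By (S1), we have
$\Sigma_t\in\fA_t^+\ox L(B_t)\ox\fA_{t+1}^-$. Since $r_t$ has rank one, (iii)
gives
$$
E_t\Sigma_tE_t=\gamma_tE_t
$$
for some scalar $\gamma_t\geq0$. If $\gamma_t$ were zero, then $\Sigma_tE_t=0$,
and \eqref{eq:Phi} would give $\Phi=0$. So we can define
$$
V_t:=\gamma_t^{-1/2}\,\Sigma_tE_t .
$$
This is a partial isometry with $V_t^*V_t=E_t$.

To bound its width at $I$, take $\fD_I^\pm$ and $e_I^\pm$ from (iv) for the two
masks, and let $r_I$ be the tensor factor of $r_t$ in the columns of $I$. Apply
Lemma \ref{lem:width} to $X=\gamma_t^{-1/2}\Sigma_t$ and $E=E_t$, with
$$
\fD=\fD_I^+\ox L(B_t\cap\tilde T_I^t)\ox\fD_I^-,\qquad
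e=e_I^+\ox r_I\ox e_I^- .
$$
Its hypotheses hold by (iv) and (S1), and $\rk_\fD(e)\leq d^{52}$ by (R3). So
the width is at most $(d^{16}+1)d^{52}+1\leq d^{121}$. Theorem \ref{thm:tree}
gives a tree circuit on $\tilde T^t$ implementing a unitary $w_t$ with
$w_tE_t=V_t$. These act on disjoint bands. Hence the second round takes $\Xi$
to
$$
\prod_tw_t\,\Xi=\prod_tV_t\,\Xi=\prod_t\gamma_t^{-1/2}\Sigma_t\ \Xi ,
$$
which equals $\Phi/\|\Phi\|$ by \eqref{eq:Phi}.
\end{proof}

\begin{para}{\bf If the gates must be geometrically local.}\label{par:local}
Suppose that the ancillas are stationed at points of $\ZZ^2$, a bounded number
at each, and that gates may act only on sets of bounded diameter. Station $M_I$
in an own column of $I$, in its band. To apply $U_I$, move its inputs to $M_I$
by swaps through spare ancillas, and return them afterwards. This takes depth
$O(|I|)$ and stays inside $T_I$, so the nodes of one level can still be treated
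in parallel. The length of the nodes at least doubles every two levels. Hence
the states of Theorem \ref{thm:main} are prepared exactly by geometrically
local circuits of depth $O(n)$.
\end{para}

\section{Examples from other lattices}\label{sec:ex}

Since the local dimension in Theorem \ref{thm:main} is arbitrary, several other
geometries reduce to the square. One of them shows that our bounds cannot be
improved.

\begin{para}{\bf Grouping and folding.}\label{par:fold}
We use the reductions described in \cite{Has}. Commuting terms of bounded range
on a two dimensional Euclidean lattice become plaquette terms after the sites
are grouped into blocks of bounded size. Periodic boundary conditions are
removed by folding each coordinate by $x\mapsto\min(x,m-1-x)$, where $m$ is the
period. This map takes neighbours to equal or neighbouring points, and it is at
most two-to-one. So in these cases too there is an exact ground state of linear
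circuit size and logarithmic depth. The number of original qudits in a gate
then depends on the lattice and on the range.

One may also merge all sites along further coordinate directions. For fixed
local dimension and range, a slab of size $n\times n\times O(\log n)$ then has
a ground state prepared by polynomially many two-qubit gates. For a cube of
side $n$ in a fixed dimension $k\geq3$ we obtain $\exp O(n^{k-2})$ two-qubit
gates, whereas the reduction to a chain in \cite{BV} gives $\exp O(n^{k-1})$.
\end{para}

\begin{para}{\bf The toric code.}
The number of gates in Theorem \ref{thm:main} is optimal, since every site must
be acted upon if the unique ground state is $|1\cdots1\rangle$. For the depth
we recall the standard light cone argument, cf.\ \cite{BHV}.

Folding the toric code \cite{Kit} on a torus of side $2n$ gives a commuting
Hamiltonian on the $n\times n$ square with eight qubits per site. Its ground
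space has dimension four, and an operator on fewer than $2n$ of the qubits has
the same expectation value in all ground states. Let a circuit $U$ of depth
$\Delta$ prepare a ground state $\Psi$. Up to a phase,
$\Psi\ox|0\cdots0\rangle$ is the only unit vector fixed by all projections
$U|0\rangle\langle0|_jU^*$, where $j$ runs over the qudits. Each of them acts
on at most $8\cdot400^\Delta$ qubits of the code. If this number were less than
$2n$, they would also fix $\Psi'\ox|0\cdots0\rangle$ for a ground state $\Psi'$
orthogonal to $\Psi$. Hence $\Delta=\Omega(\log n)$.

For geometrically local gates, each of these projections acts within four
squares of side $O(\Delta)$ on the torus. Such a region cannot distinguish the
ground states unless $\Delta=\Omega(n)$. So the depth in Paragraph
\ref{par:local} is optimal as well.
\end{para}

\section{The search problem}\label{sec:search}

The proof of Theorem \ref{thm:main} starts from an eigenvector and works with
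algebras of exponential dimension. It is therefore not an efficient way of
finding the gates. Some computational help is to be expected, because already
for classical Hamiltonians it is $\mathsf{NP}$-hard to find a ground state. We
show that an $\mathsf{NP}$ oracle is enough.

\begin{lemma}\label{lem:contract}
For a two-round circuit with arbitrary gates, applied to $|0\cdots0\rangle$,
the expectation value of an operator acting on a plaquette can be computed by
$d^{O(1)}n$ arithmetic operations.
\end{lemma}

\begin{proof}
Expanding the operator in at most $d^8$ summands, we may assume that it is a
product of single site operators. The plaquette meets at most two bands of the
second round, and these meet at most three bands of the first round. In the
expectation value, all other tree circuits cancel against their adjoints.

What remains is a tensor network. Assign to a node $I$ all occurrences of the
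gates $U_I$ and $U_I^*$ of these five bands, together with the single site
operators and the vectors $|0\rangle$ on its own columns and on its registers
$M_I$. Assign the gates $G$ and $G^*$ to the root. Each node receives a bounded
number of tensors, each with $d^{O(1)}$ entries. The only wires between
different nodes are those of the registers $M_K$, which join $K$ to its parent.
There are at most four such wires for each of the five bands. Hence we have a
tree tensor network with bonds of dimension $d^{O(1)}$. As in \cite{SDV}, it
can be contracted from the leaves to the root at a cost of $d^{O(1)}$ per node.
\end{proof}

In particular, the circuit of Theorem \ref{thm:main} is a classically checkable
certificate of its own energy.

\begin{theorem}\label{thm:search}
There is a deterministic algorithm with an $\mathsf{NP}$ oracle which does the
following. Its input is $0<\varepsilon<1$ and a commuting Hamiltonian $h$ whose
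summands have norm at most $1$ and entries in $\mathbb Q(i)$. It runs in time
polynomial in the length of the input and in $\log(1/\varepsilon)$. It returns
a two-round circuit whose output has energy at most $\lambda+\varepsilon$,
where $\lambda$ is the least eigenvalue of $h$. If the summands are
projections, then the weight of the output outside the ground space is at most
$\varepsilon$.
\end{theorem}

\begin{proof}
For an integer $b$, consider the two-round circuits in which each of the gates
$U_I$ and $G$ has the form $\exp(iA)$, where $A$ is self-adjoint and the real
and imaginary parts of its entries lie in $[-4,4]\cap2^{-b}\ZZ$. Such a circuit
is described by $d^{O(1)}n^2b$ bits.

By Theorem \ref{thm:main}, some two-round circuit has energy exactly $\lambda$.
Write its gates as $\exp(iA)$ with $\|A\|\leq\pi$, and round the entries of
each $A$. This changes each of the $O(n^2)$ gates by at most $d^{O(1)}2^{-b}$
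in norm. Since $\|h\|\leq n^2$, a suitable $b=O(\log(nd/\varepsilon))$ yields a
circuit in our class of energy at most $\lambda+\varepsilon/3$.

The energy of any circuit in the class can be computed to within
$\varepsilon/3$ in polynomial time. Indeed, approximate the exponentials by
dyadic matrices to within a small constant multiple of $\varepsilon/n^4$ in
norm, and apply Lemma \ref{lem:contract} to each summand of $h$ in exact
arithmetic. The numbers which occur have polynomially many digits, because the
contraction is multilinear in $O(n)$ tensors.

The computed value is thus a polynomial time function of the describing string.
With an $\mathsf{NP}$ oracle we find its minimum by binary search, and then a
minimizing string bit by bit. The true energy of that circuit is at most
$\lambda+\varepsilon/3+2\varepsilon/3$.

Finally, a sum of commuting projections has integer eigenvalues. So every
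eigenvalue other than $\lambda$ is at least $\lambda+1$, which gives the last
claim.
\end{proof}

Running the resulting circuit prepares a ground state of a two dimensional
commuting projector Hamiltonian, with exponentially small error, in quantum
polynomial time after classical queries to an $\mathsf{NP}$ oracle. The
separation contemplated in \cite{BH} therefore does not occur on two
dimensional Euclidean lattices.

\end{document}
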